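\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,hypertexnames=false]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{{\bf 1}}
\newcommand{\zero}{{\bf 0}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{openproblem}[theorem]{Open Problem}

\title{A Short Deterministic Proof that Linear Programs\\
Can Be Solved in Matrix Multiplication Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
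We give a short, self-contained proof of Song's theorem~\cite{son26} that a
feasible bounded-box linear program with $n$ variables, $d\le n$ equality
constraints and input scale $W$ can be solved to additive accuracy $\epsilon$
in $O((n^\omega+n^2\log n)\log(nW/\epsilon))$ arithmetic operations. Our
algorithm is deterministic, so the bound holds in the worst case. It alternates
between computing an orthogonal projection and running one
multiplicative-weights loop, and it needs no data structure beyond arrays.
\end{abstract}

\section{Introduction}\label{sec:intro}

A linear program with $n$ variables and $\Theta(n)$ constraints contains a
dense linear system as a special case. It is natural to ask whether the
inequalities make the problem any more expensive than that system.

Khachiyan~\cite{k79} and Karmarkar~\cite{k84} gave the first polynomial-time
algorithms. Renegar~\cite{r88} showed that about $\sqrt n$ Newton steps suffice
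to halve the error, and Vaidya~\cite{v89} used fast matrix multiplication to
share work between these steps. Cohen, Lee, and Song~\cite{cls19} reached the
matrix multiplication exponent known at the time. Van den Brand~\cite{b20}
derandomized their result, and Jiang, Song, Weinstein, and Zhang~\cite{jswz21}
lowered one of its additive terms. All three bounds contain a fixed power of
$n$ larger than $n^2$.

Song~\cite{son26} recently removed the additive polynomial terms, answering a
question from his thesis~\cite{son19}. His algorithm computes one projection
for each constant-factor decrease of the duality gap. It then returns to the
central path by solving a nonlinear fixed-point equation in $O(n^2\log n)$
expected time. The solver makes $\Theta(n^2\log n)$ random coordinate steps, so
an average step must take constant time. This is arranged with partial inner
products, trees of Gaussian sketches, an exact $\ell_2$ sampler built on a
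reciprocal coin, a shrinking process, and restarts. To our knowledge, this is
the only previous proof of the bound.

\paragraph{Fast matrix multiplication.}
The exponent $\omega$ measures the cost of multiplying two square matrices.
Strassen~\cite{s69} proved $\omega<3$, and a recent preprint~\cite{o26} gives
$\omega\le9/4$. Our argument does not depend on the value of $\omega$ and does
not use bounds for rectangular products.

\paragraph{Projection and rescaling.}
Chubanov's method~\cite{c15} and its relatives~\cite{ps17,dvz20} also alternate
between a projection and a cheap inner loop, whose output is used to rescale
the variables. Hoberg and Rothvoss~\cite{hr17} combined rescaling with
multiplicative weights. In these methods a rescaling is only guaranteed to
improve a volume-like quantity by a constant factor, so the bounds on the
number of rescalings are at least linear in the dimension. Li, Tang, and
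Fang~\cite[Theorem~7]{ltf26} rescale all coordinates at once, using a linear
number of auxiliary linear programs to choose the scaling.

\subsection{Key research questions}\label{sec:questions}

The statement of Song's theorem is much simpler than its proof, and the proof
uses randomness throughout. This raises two questions.
\begin{enumerate}
\item Does the bound have an elementary proof of a few pages?
\item Can a deterministic algorithm attain it, with no additional logarithmic
factor?
\end{enumerate}

\subsection{Our results}\label{sec:results}

We answer both questions affirmatively.

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
Let $A\in\R^{d\times n}$ with $d\le n$, and suppose that
$\OPT:=\min\{c^\top x:Ax=b,\ \ell\le x\le u\}$ is feasible. For
$0<\epsilon\le1$, a deterministic algorithm finds $x_\out$ with
\[
 \ell\le x_\out\le u,\qquad \|Ax_\out-b\|_\infty\le\epsilon,\qquad
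 c^\top x_\out\le\OPT+\epsilon
\]
in $O((n^\omega+n^2\log n)\log(nW/\epsilon))$ arithmetic operations, where $W$
bounds the size of the input as in Eq.~\eqref{eq:W}.
\end{theorem}

This contains the main theorem of~\cite{son26}, both in its informal version
(Theorem~1.1 there) and in its formal version, including the $O(n^2)$ memory
bound. We do not need $A$ to have full row rank. The separate result
of~\cite{son26} on sparse matrices is not considered here.
Table~\ref{tab:times} lists the dense bounds.

\begin{table}[!ht]
\centering
\begin{tabular}{|l|l|l|l|l|}
\hline
Year & Authors & Reference & Running time & Deterministic\\
\hline
1989 & Vaidya & \cite{v89} & $n^{5/2}$ & yes\\
2019 & Cohen, Lee, Song & \cite{cls19} & $n^\omega+n^{5/2-\alpha/2}+n^{2+1/6}$ & no\\
2020 & van den Brand & \cite{b20} & $n^\omega+n^{5/2-\alpha/2}+n^{2+1/6}$ & yes\\
2021 & Jiang et al. & \cite{jswz21} & $n^\omega+n^{5/2-\alpha/2}+n^{2+1/18}$ & no\\
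2026 & Song & \cite{son26} & $n^\omega+n^2\log n$ & no\\
2026 & This work & Theorem~\ref{thm:main} & $n^\omega+n^2\log n$ & yes\\
\hline
\end{tabular}
\caption{Arithmetic costs for $d=\Theta(n)$, without the accuracy factor. Here
$\alpha$ is the dual exponent of matrix multiplication. The first four rows
also suppress $n^{o(1)}$ factors.}
\label{tab:times}
\end{table}

\noindent\textbf{Remark (Comparison with Song).}
We keep the overall plan of~\cite{son26}: compute one projection $P$ per
constant-factor gain, then work with the reflection $R=2P-I$ one coordinate at
a time, using that $R$ does not increase Euclidean length. The difference is
the inner problem. Instead of solving a centering equation to high accuracy,
we find any vector $z$ with
\begin{equation}\label{eq:goal}
 z\ge\one\qquad\text{and}\qquad |Rz|\le z+2\cdot\one .
\end{equation}
These are linear inequalities with constant slack, and they suffice to contract
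a potential by the factor $8/9$. The slack makes the inner loop much shorter.
Song's solver visits a coordinate at a rate at least quadratic in its size,
while ours visits it at a rate that is linear on average. As a result we make
only $O(n\log n)$ coordinate changes, and can afford to read a full column of
$R$ for each one.

\medskip
\noindent\textbf{Remark (Other sources).}
The inner loop is a multiplicative-weights method~\cite{gk95,ahk12}. Its
variable step length follows Garg and K\"onemann~\cite{gk07}. Refreshing a
weight only when a counter fills up is familiar from packing and covering
algorithms~\cite{y14} and from quantized-state simulation~\cite{kj01}.
Eq.~\eqref{eq:goal} can be read as a matrix game with bounded row and column
norms, to be solved to accuracy about $1/n$. The randomized methods of Carmon,
Jin, Sidford, and Tian~\cite{cjst20} for such games suggested that nearly
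quadratic time is possible. Starting from the all-ones vector with one
homogenizing variable is in the spirit of~\cite{ytm94}, and combining the
primal and the dual into one system is standard. We use no theorem from these
works or from~\cite{son26}. The only imported results are the minimax theorem
and fast matrix inversion.

\subsection{Open problems}\label{sec:open}

When $\omega=2$, the inner loop dominates our running time.

\begin{openproblem}[Removing the logarithm]
Given $R\in\R^{n\times n}$ with $\|R\|_{\rm op}\le1$, can a solution of
Eq.~\eqref{eq:goal} be found in $O(n^2)$ operations? Any absolute constant may
replace the constant $2$.
\end{openproblem}

Like~\cite{son26}, we count exact arithmetic operations and make no claim about
bit complexity.

\section{Preliminaries}\label{sec:prelim}

Section~\ref{sec:notation} sets up notation and the cost model.
Section~\ref{sec:tools} records two standard facts, and
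Section~\ref{sec:matmul} gives the cost of the linear algebra.

\subsection{Notation}\label{sec:notation}

Let $[n]:=\{1,\ldots,n\}$. The symbols $\zero$, $\one$, $I$ and $e_i$ stand for
the zero vector, the all-ones vector, the identity matrix and the $i$th unit
vector. Products, quotients, absolute values, minima, maxima and inequalities
of vectors are taken coordinate by coordinate. For a matrix $A$, the norm
$\|A\|_{\rm op}$ is its largest singular value, and
$\|A\|_1:=\sum_{i,j}|A_{ij}|$. Logarithms are natural unless a base is shown.

\paragraph{Arithmetic model.}
Addition, subtraction, multiplication, division and comparison of real numbers
have unit cost. This is the model of~\cite{son26} without its square roots and
random draws.

\subsection{Basic tools}\label{sec:tools}

\begin{lemma}[Minimax theorem, see~\cite{s58}]\label{lem:minimax}
Let $\mathcal X\subset\R^n$ and $\mathcal Y\subset\R^d$ be nonempty, compact and
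convex, and let $F(x,y)$ be affine in each argument. Then there are
$\widehat x\in\mathcal X$ and $\widehat y\in\mathcal Y$ with
$\max_{y\in\mathcal Y}F(\widehat x,y)=\min_{x\in\mathcal X}F(x,\widehat y)$.
\end{lemma}

\begin{lemma}\label{lem:exp}
For every real $g\le1$, we have $e^g\le1+g+g^2$.
\end{lemma}
\begin{proof}
For $g\le0$, Taylor's theorem gives $e^g\le1+g+g^2/2$. For $0\le g\le1$, the
power series gives $e^g-1-g\le(e-2)g^2$.
\end{proof}

\subsection{Matrix multiplication bounds}\label{sec:matmul}

Throughout, $\omega\ge2$ is any exponent such that $N\times N$ matrices can be
multiplied in $O(N^\omega)$ operations and $O(N^2)$ space. A recursive bilinear
algorithm meets the space bound when it computes its subproducts one after
another. If $\omega$ is instead defined as an infimum, the usual arbitrarily
small loss in the exponent applies, as it does in~\cite{son26}. A symmetric
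positive definite matrix of order $N$ can be inverted within the same time and
space bounds, by recursing on a leading block and its Schur
complement~\cite{s69,bh74}.

\section{Dense LP algorithm and its analysis}\label{sec:lp}

In Section~\ref{sec:onestep}, we turn a solution of Eq.~\eqref{eq:goal} into a
step that contracts a potential. In Section~\ref{sec:feasibility}, we repeat
this step to solve linear inequalities. In Section~\ref{sec:guarantee}, we
write the LP as a system of inequalities and prove the main theorem. The
procedure \textsc{Majorize}, which solves Eq.~\eqref{eq:goal}, is given in
Section~\ref{sec:majorize}.

\subsection{Potential contraction and OneStep}\label{sec:onestep}

The iterate is a positive vector $x$. We measure it against a nonnegative
vector $x^*$ in the kernel of the constraint matrix, through the potential
$\sum_i x_i^*/x_i$. The algorithm does not know $x^*$.

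\begin{algorithm}[!ht]
\caption{\textsc{OneStep}}\label{alg:onestep}
\begin{algorithmic}[1]
\Procedure{OneStep}{$G\in\R^{m\times N},x\in\R^N_{>0}$}
  \Comment{Lemma~\ref{lem:onestep}}
\State $X\gets\diag(x)$; $P\gets I-XG^\top(GX^2G^\top)^{-1}GX$.
\State $z\gets\Call{Majorize}{2P-I}$. \Comment{Algorithm~\ref{alg:majorize}}
\State \Return $x^{\new}\gets X(\one+Pz/4)$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Correctness of OneStep]\label{lem:onestep}
Let $G\in\R^{m\times N}$ have full row rank, with $N\ge2$, and let $x>\zero$.
Algorithm~\ref{alg:onestep} has the following guarantees.
\begin{itemize}
\item[(a)] We have $x^{\new}>\zero$ and $Gx^{\new}=Gx$.
\item[(b)] Every $x^*\ge\zero$ with $Gx^*=\zero$ satisfies
$\sum_{i=1}^N x^*_i/x^{\new}_i\le\frac89\sum_{i=1}^N x_i^*/x_i$.
\item[(c)] It takes $O(N^\omega+N^2\log N)$ operations and $O(N^2)$ space.
\end{itemize}
\end{lemma}
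\begin{proof}
The matrix $GX^2G^\top$ is positive definite, and $P$ is the orthogonal
projection onto $\ker(GX)$. Hence $R:=2P-I$ is orthogonal, and
Theorem~\ref{thm:majorize} gives $z\ge\one$ and $|Rz|\le z+2\cdot\one$. Define
\[
 \xi:=\one+\frac{Pz}{4}=\one+\frac{z+Rz}{8},\qquad
 \sigma:=\one+\frac{(I-P)z}{4}=\one+\frac{z-Rz}{8}.
\]
For every $i\in[N]$, the two bounds on $z$ imply
\begin{equation}\label{eq:xisigma}
 \xi_i\ge3/4,\qquad \sigma_i\ge3/4,\qquad \xi_i+\sigma_i\ge9/4 .
\end{equation}

{\bf Proof of Part (a).}
We have $x^{\new}=X\xi>\zero$, and $Gx^{\new}-Gx=GXPz/4=\zero$.

{\bf Proof of Part (b).}
We have
\begin{equation}\label{eq:product}
 \xi_i\sigma_i\ge\frac34(\xi_i+\sigma_i)-\frac9{16}\ge\frac98,
\end{equation}
where the first step expands $(\xi_i-3/4)(\sigma_i-3/4)\ge0$, and the second
step uses the last bound in Eq.~\eqref{eq:xisigma}. The vector $y:=x^*/x$ is
nonnegative and lies in $\ker(GX)$. Therefore
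\[
 \sum_{i=1}^N\frac{x_i^*}{x_i^{\new}}=\sum_{i=1}^N\frac{y_i}{\xi_i}
 \le\frac89\,y^\top\sigma=\frac89\,y^\top\one,
\]
where the second step uses Eq.~\eqref{eq:product} and $y\ge\zero$, and the
third step uses $y^\top(I-P)=\zero^\top$.

{\bf Proof of Part (c).}
Forming $P$ takes one positive definite inversion and a constant number of
products, all of order at most $N$. Theorem~\ref{thm:majorize}-(b) bounds the
remaining work.
\end{proof}

\subsection{Solving linear inequalities}\label{sec:feasibility}

A small potential forces $x_i$ to be large wherever $x_i^*$ is positive. We
apply this to a homogenizing coordinate. Since $Gx$ never changes, dividing by
that coordinate makes the residual small.

\begin{algorithm}[!ht]
\caption{\textsc{Feasible}}\label{alg:feasible}
\begin{algorithmic}[1]
\Procedure{Feasible}{$B\in\R^{m\times k},h\in\R^m,U,\delta$}
  \Comment{Lemma~\ref{lem:feasible}}
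\State $N\gets2k+m+1$; $G\gets\begin{bmatrix}B&-B&I&-h\end{bmatrix}$; $x\gets\one\in\R^N$.
\State Let $K$ be the least positive integer with $(8/9)^KN^3U^3\le\delta$.
\State Repeat $K$ times: $x\gets\Call{OneStep}{G,x}$.
  \Comment{Algorithm~\ref{alg:onestep}}
\State Split $x=(x^{(1)},x^{(2)},x^{(3)},x_N)$ according to the four blocks of $G$.
\State \Return $v\gets(x^{(1)}-x^{(2)})/x_N$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Approximate feasibility]\label{lem:feasible}
Let $0<\delta\le1\le U$. Suppose that all entries of $B$ and $h$ have magnitude
at most $U$, and that some $v^*$ satisfies $Bv^*\le h$ and
$\|v^*\|_\infty\le U$. Then Algorithm~\ref{alg:feasible} returns $v$ with
$Bv\le h+\delta\one$ after $O(\log(NU/\delta))$ calls to
\textnormal{\textsc{OneStep}}.
\end{lemma}
\begin{proof}
The identity block gives $G$ full row rank. The vector
\[
 x^*:=(\max\{v^*,\zero\},\ \max\{-v^*,\zero\},\ h-Bv^*,\ 1)
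\]
is nonnegative and satisfies $Gx^*=\zero$. Each of its entries is at most
$(k+1)U^2\le NU^2$. For the final $x$, we have
\[
 \frac1{x_N}\le\sum_{i=1}^N\frac{x_i^*}{x_i}\le(8/9)^K\|x^*\|_1
 \le(8/9)^KN^2U^2\le\frac{\delta}{NU},
\]
where the first step keeps only the last term of the sum, the second step
applies Lemma~\ref{lem:onestep}-(b) $K$ times starting from $x=\one$, the third
step uses the bound on the entries of $x^*$, and the fourth step is the choice
of $K$. By Lemma~\ref{lem:onestep}-(a), we have $Gx=G\one$ and
$x^{(3)}>\zero$. Every entry of $G\one$ is at most $NU$, so
\[
 Bv-h=\frac{G\one-x^{(3)}}{x_N}\le\frac{NU}{x_N}\,\one\le\delta\one .
 \qedhere
\]
\end{proof}

\subsection{The LP guarantee}\label{sec:guarantee}

Let $A\in\R^{d\times n}$, $b\in\R^d$ and $c,\ell,u\in\R^n$ define a feasible
program
\begin{equation}\label{eq:lp}
 \OPT:=\min\{c^\top x:Ax=b,\ \ell\le x\le u\},
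\end{equation}
and let $0<\epsilon\le1$. Set
\begin{equation}\label{eq:W}
 W:=\max\{2,\|A\|_1,\|c\|_\infty,\|\ell\|_\infty,\|u\|_\infty\},\quad
 M:=\frac{4nW^2}{\epsilon},\quad U:=2MW^2,\quad \delta:=\frac{\epsilon}{4nW}.
\end{equation}
We express near-optimality by linear inequalities in
$(x,y,p)\in\R^n\times\R^d\times\R^n$:
\begin{gather}
 \ell\le x\le u,\qquad -(\epsilon/2)\one\le Ax-b\le(\epsilon/2)\one,
 \label{eq:primal}\\
 p\le\ell\,(c-A^\top y),\qquad p\le u\,(c-A^\top y),\label{eq:dual}\\
 c^\top x\le b^\top y+\one^\top p.\label{eq:gap}
\end{gather}
The products in Eq.~\eqref{eq:dual} are coordinatewise. The slack $\epsilon/2$
ensures that a small solution exists, even if every optimal dual solution of
Eq.~\eqref{eq:lp} is huge.

\begin{lemma}[Primal-dual system]\label{lem:system}
Write Eqs.~\eqref{eq:primal}--\eqref{eq:gap} as $Bv\le h$, with $v=(x,y,p)$.
\begin{itemize}
\item[(a)] All entries of $B$ and $h$ have magnitude at most $U$, and the
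system has a solution $v^*$ with $\|v^*\|_\infty\le U$.
\item[(b)] If $Bv\le h+\delta\one$, then $x_\out:=\min\{u,\max\{\ell,x\}\}$
satisfies $\|Ax_\out-b\|_\infty\le\epsilon$ and
$c^\top x_\out\le\OPT+\epsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix an optimal solution $x^\circ$ of Eq.~\eqref{eq:lp}.

{\bf Proof of Part (a).}
Since $\|b\|_\infty=\|Ax^\circ\|_\infty\le W^2$, every entry of $B$ and $h$ has
magnitude at most $2W^2\le U$. Apply Lemma~\ref{lem:minimax} to
$F(x,y):=c^\top x+y^\top(b-Ax)$ on the sets $\{\ell\le x\le u\}$ and
$\{\|y\|_1\le M\}$, and define
$\widehat p:=\min\{\ell\,(c-A^\top\widehat y),\ u\,(c-A^\top\widehat y)\}$. We have
\[
 c^\top\widehat x+M\|A\widehat x-b\|_\infty
 =b^\top\widehat y+\one^\top\widehat p\le F(x^\circ,\widehat y)=\OPT,
\]
where the first step evaluates the two sides of the minimax identity, the
second step bounds the minimum over the box by the value at $x^\circ$, and the
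third step uses $Ax^\circ=b$. The first step gives Eq.~\eqref{eq:gap}, and
Eq.~\eqref{eq:dual} holds by the definition of $\widehat p$. Since
$\OPT-c^\top\widehat x\le2nW^2$, we also get
$\|A\widehat x-b\|_\infty\le2nW^2/M=\epsilon/2$, which gives
Eq.~\eqref{eq:primal}. Finally, $\|\widehat x\|_\infty\le W$,
$\|\widehat y\|_\infty\le M$, and $\|\widehat p\|_\infty\le W(W+WM)\le U$. Take
$v^*:=(\widehat x,\widehat y,\widehat p)$.

{\bf Proof of Part (b).}
The relaxed form of Eq.~\eqref{eq:primal} gives
$\|x_\out-x\|_\infty\le\delta$, and hence
\[
 \|Ax_\out-b\|_\infty\le\epsilon/2+\delta+W\delta\le\epsilon .
\]
Each $x_j^\circ$ is a convex combination of $\ell_j$ and $u_j$, so the relaxed
form of Eq.~\eqref{eq:dual} gives $p_j\le x^\circ_j(c-A^\top y)_j+\delta$.
Summing over $j$ and using $Ax^\circ=b$ yields
$b^\top y+\one^\top p\le\OPT+n\delta$. Therefore
\[
 c^\top x_\out\le c^\top x+nW\delta\le\OPT+(n+1+nW)\delta\le\OPT+\epsilon,
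\]
where the first step uses $\|x_\out-x\|_\infty\le\delta$, the second step uses
the relaxed form of Eq.~\eqref{eq:gap}, and the third step uses $n+1\le nW$ and
the definition of $\delta$.
\end{proof}

The main algorithm forms $B$ and $h$, calls $\textsc{Feasible}(B,h,U,\delta)$,
and clips the $x$-part of the answer to the box.

\begin{theorem}[Formal version of Theorem~\ref{thm:informal}]\label{thm:main}
Let $1\le d\le n$ and $0<\epsilon\le1$. Suppose that the program in
Eq.~\eqref{eq:lp} is feasible, and define $W$ by Eq.~\eqref{eq:W}. The main
algorithm is deterministic and has the following guarantees.
\begin{itemize}
\item[(a)] It returns $x_\out$ with $\ell\le x_\out\le u$.
\item[(b)] We have $\|Ax_\out-b\|_\infty\le\epsilon$.
\item[(c)] We have $c^\top x_\out\le\OPT+\epsilon$.
\item[(d)] It performs $O((n^\omega+n^2\log n)\log(nW/\epsilon))$ operations.
\item[(e)] It uses $O(n^2)$ space.
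\end{itemize}
\end{theorem}
\begin{proof}
{\bf Proof of Parts (a), (b), and (c).}
Lemma~\ref{lem:system}-(a) verifies the hypotheses of
Lemma~\ref{lem:feasible}, so the call returns $v$ with $Bv\le h+\delta\one$.
Clipping gives Part~(a), and Lemma~\ref{lem:system}-(b) gives Parts~(b)
and~(c).

{\bf Proof of Parts (d) and (e).}
The system has $k=2n+d$ unknowns and $m=4n+2d+1$ inequalities. Thus $N\le14n$,
and the system is formed in $O(n^2)$ operations. Eq.~\eqref{eq:W} gives
$\log(NU/\delta)=O(\log(nW/\epsilon))$, which bounds the number of calls to
\textsc{OneStep}. Lemma~\ref{lem:onestep}-(c) bounds the cost of each call, and
successive calls reuse the same space.
\end{proof}

\section{The majorization procedure}\label{sec:majorize}

In Section~\ref{sec:procedure}, we state the guarantee of \textsc{Majorize} and
describe the procedure. In Section~\ref{sec:period}, we prove two inequalities
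for a single coordinate between consecutive refreshes. In
Section~\ref{sec:size}, we sum them. In Section~\ref{sec:work}, we deduce
correctness and the running time. Nothing in this section depends on
Section~\ref{sec:lp}.

\subsection{Main procedure}\label{sec:procedure}

\begin{theorem}[Majorize]\label{thm:majorize}
Let $N\ge2$, and let $R\in\R^{N\times N}$ satisfy $\|R\|_{\rm op}\le1$.
Algorithm~\ref{alg:majorize} has the following guarantees.
\begin{itemize}
\item[(a)] It returns $z\in\R^N$ with $z\ge\one$ and $|Rz|\le z+2\cdot\one$.
\item[(b)] It takes $O(N^2\log N)$ operations and $O(N)$ space in addition
to $R$.
\end{itemize}
\end{theorem}

The output is the average of a vector $a\ge\one$ that evolves while a clock
runs from $0$ to $T=O(\log N)$. Write $q:=|Ra|$. We want $a_i$ to keep up with
$q_i$ on average, so we let $a_i-1$ grow exponentially at rate $q_i-a_i-1$. The
coordinates cannot all grow, because $\|q\|_2\le\|a\|_2$. To save work, we
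record the growth of coordinate $i$ in a counter $g_i$, and apply it only when
a second counter $f_i$, which integrates $a_i+q_i$, reaches $1/4$.

\begin{algorithm}[!ht]
\caption{\textsc{Majorize}}\label{alg:majorize}
\begin{algorithmic}[1]
\Procedure{Majorize}{$R\in\R^{N\times N}$} \Comment{Theorem~\ref{thm:majorize}}
\State $T\gets2\lceil\log_2(4N)\rceil$; $t\gets0$; $a\gets2\cdot\one$;
  $r\gets Ra$; $z,f,g\gets\zero$.
\While{$t<T$}
  \State $q\gets|r|$; choose $i\in[N]$ minimizing $(1/4-f_i)/(a_i+q_i)$.
  \State $\eta\gets\min\{(1/4-f_i)/(a_i+q_i),\ T-t\}$.
  \State $t\gets t+\eta$; $z\gets z+(\eta/T)a$. \Comment{Advance the clock}
  \State $f\gets f+\eta(a+q)$; $g\gets g+\eta(q-a-\one)$.
  \State $\Delta\gets(a_i-1)(g_i+g_i^2)$. \Comment{Refresh coordinate $i$}
  \State $a_i\gets a_i+\Delta$; $r\gets r+\Delta Re_i$; $f_i\gets0$; $g_i\gets0$.
\EndWhile
\State \Return $z$.
\EndProcedure
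\end{algorithmic}
\end{algorithm}

A refresh multiplies $a_i-1$ by $1+g_i+g_i^2>0$, so $a>\one$ at all times. The
update of $r$ preserves $r=Ra$. The choice of $\eta$ preserves
$\zero\le f\le\one/4$, and in particular $\eta\ge0$. Ties in the choice of $i$
are broken arbitrarily.

\begin{definition}[Periods]\label{def:periods}
Stop Algorithm~\ref{alg:majorize} after any finite number of iterations, and
let $t\le T$ be the value of the clock. If an iteration advances the clock
across an interval, let $a(s)$ and $q(s)$ on that interval be the vectors it
uses before its refresh.

The refreshes of coordinate $i$ cut $[0,t]$ into consecutive intervals,
possibly of length zero, called the \emph{periods} of $i$. On a period $J$, the
value $a_i$ is constant. The \emph{closing value} of $J$ is
\[
 a_i^+:=1+(a_i-1)(1+g_J+g_J^2),\qquad\text{where}\quad
 g_J:=\int_J(q_i(s)-a_i-1)\d s .
\]
Let $\widehat a_i>1$ be the closing value of the last period of $i$.
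\end{definition}

The closing value of any other period is the value of $a_i$ on the next period.
Also, $\int_J(a_i+q_i(s))\d s$ is the value reached by the counter $f_i$, so
every period satisfies
\begin{equation}\label{eq:budget}
 \int_J(a_i+q_i(s))\d s\le1/4 .
\end{equation}

\subsection{One period}\label{sec:period}

The first inequality below says that $a_i$ grows if it lags behind $q_i$. The
second says that this growth is paid for by $q_i^2-a_i^2$.

\begin{lemma}[One period]\label{lem:period}
Every period $J$ of coordinate $i$ satisfies the following bounds.
\begin{itemize}
\item[(a)] $\int_J(q_i(s)-a_i-1)\d s\le\log(a_i^+-1)-\log(a_i-1)$.
\item[(b)] $2(a_i^+-a_i)\le\int_J(q_i(s)^2-a_i^2-2a_i+7)\d s$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Eq.~\eqref{eq:budget} gives $g_J\le1/4$. Lemma~\ref{lem:exp} then gives
$g_J\le\log(1+g_J+g_J^2)$, which is the claim.

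{\bf Proof of Part (b).}
Let $\tau$ be the length of $J$. Both sides vanish if $\tau=0$, so assume
$\tau>0$ and put $\rho:=g_J/\tau$. The mean of $q_i$ on $J$ is then
$a_i+1+\rho$. We have
\begin{align*}
 2(a_i^+-a_i)
 &=\tau\big(2(a_i-1)\rho+2(a_i-1)\tau\rho^2\big)\\
 &\le\tau\big(2(a_i-1)\rho+\rho^2/2\big)\\
 &\le\tau\big(2(a_i-1)\rho+\rho^2/2+(\rho+4)^2/2\big)\\
 &=\tau\big((a_i+1+\rho)^2-a_i^2-2a_i+7\big)\\
 &\le\int_J(q_i(s)^2-a_i^2-2a_i+7)\d s .
\end{align*}
The first step is the definition of $a_i^+$. The second step uses
$a_i\tau\le1/4$, which follows from Eq.~\eqref{eq:budget}. The third step adds
a square. The fourth step holds because both brackets equal
$2a_i\rho+2\rho+\rho^2+8$. The fifth step bounds the squared mean of $q_i$ by
the mean of $q_i^2$.
\end{proof}

\subsection{Size bounds}\label{sec:size}

Both parts of Lemma~\ref{lem:period} telescope over the periods of a
coordinate. After summing Part~(b) over the coordinates as well, we can discard
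the squares.

\begin{lemma}[Size bounds]\label{lem:size}
In the setting of Definition~\ref{def:periods}, the following hold.
\begin{itemize}
\item[(a)] $\|\widehat a\|_1+\int_0^t\|a(s)\|_1\d s\le4NT$.
\item[(b)] $\int_0^tq_i(s)\d s\le\int_0^ta_i(s)\d s+2T$ for every $i\in[N]$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
We have
\begin{align*}
 2(\|\widehat a\|_1-2N)
 &\le\int_0^t\big(\|q(s)\|_2^2-\|a(s)\|_2^2-2\|a(s)\|_1+7N\big)\d s\\
 &\le-2\int_0^t\|a(s)\|_1\d s+7NT,
\end{align*}
where the first step sums Lemma~\ref{lem:period}-(b) over all periods of all
coordinates, starting from $a=2\cdot\one$, and the second step uses
$\|q(s)\|_2=\|Ra(s)\|_2\le\|a(s)\|_2$ and $t\le T$. The claim follows because
$T\ge4$ implies $2N+7NT/2\le4NT$.

{\bf Proof of Part (b).}
We have
\[
 \int_0^t(q_i(s)-a_i(s)-1)\d s\le\log(\widehat a_i-1)\le\log(4NT)\le T,
\]
where the first step sums Lemma~\ref{lem:period}-(a) over the periods of $i$,
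starting from $a_i=2$, the second step uses Part~(a), and the third step uses
$4N\le2^{T/2}$ and $T\le2^{T/2}$. Adding $t\le T$ proves the claim.
\end{proof}

\subsection{Correctness and total work}\label{sec:work}

\begin{proof}[Proof of Theorem~\ref{thm:majorize}]
{\bf Proof of Part (b).}
Suppose that the clock shows $t<T$ after $K$ iterations. In each of them,
$\eta$ equals the first term of the minimum. Each iteration therefore ends a
period for which Eq.~\eqref{eq:budget} is an equality, and these $K$ periods
are distinct. We have
\[
 \frac K4\le\int_0^t(\|a(s)\|_1+\|q(s)\|_1)\d s
 \le2\int_0^t\|a(s)\|_1\d s+2NT\le10NT,
\]
where the first step adds up these periods, the second step uses
Lemma~\ref{lem:size}-(b), and the third step uses Lemma~\ref{lem:size}-(a).
Hence the loop ends after at most $40NT+1=O(N\log N)$ iterations. An iteration
reads one column of $R$ and updates a constant number of vectors, at cost
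$O(N)$. The initial product $Ra$ costs $O(N^2)$, and $T$ is found by repeated
doubling.

{\bf Proof of Part (a).}
When the loop ends, $t=T$ and $z=\frac1T\int_0^Ta(s)\d s\ge\one$. Moreover,
\[
 |Rz|\le\frac1T\int_0^Tq(s)\d s\le z+2\cdot\one,
\]
where the first step is the triangle inequality, and the second step is
Lemma~\ref{lem:size}-(b).
\end{proof}

\begin{thebibliography}{JSWZ21}

\bibitem[AHK12]{ahk12}
S.~Arora, E.~Hazan, and S.~Kale.
The multiplicative weights update method: a meta-algorithm and applications.
\emph{Theory of Computing}, 8:121--164, 2012.

\bibitem[BH74]{bh74}
J.~R. Bunch and J.~E. Hopcroft.
Triangular factorization and inversion by fast matrix multiplication.
\emph{Mathematics of Computation}, 28:231--236, 1974.

\bibitem[Bra20]{b20}
J.~van den Brand.
A deterministic linear program solver in current matrix multiplication time.
In \emph{SODA}, 2020.

\bibitem[Chu15]{c15}
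S.~Chubanov.
A polynomial projection algorithm for linear feasibility problems.
\emph{Mathematical Programming}, 153:687--713, 2015.

\bibitem[CJST20]{cjst20}
Y.~Carmon, Y.~Jin, A.~Sidford, and K.~Tian.
Coordinate methods for matrix games.
In \emph{FOCS}, 2020. arXiv:2009.08447.

\bibitem[CLS19]{cls19}
M.~B. Cohen, Y.~T. Lee, and Z.~Song.
Solving linear programs in the current matrix multiplication time.
In \emph{STOC}, 2019. arXiv:1810.07896.

\bibitem[DVZ20]{dvz20}
D.~Dadush, L.~A. V\'egh, and G.~Zambelli.
Rescaling algorithms for conic feasibility.
\emph{Mathematics of Operations Research}, 45, 2020. arXiv:1611.06427.

\bibitem[GK95]{gk95}
M.~D. Grigoriadis and L.~G. Khachiyan.
A sublinear-time randomized approximation algorithm for matrix games.
\emph{Operations Research Letters}, 18:53--58, 1995.

\bibitem[GK07]{gk07}
N.~Garg and J.~K\"onemann.
Faster and simpler algorithms for multicommodity flow and other fractional
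packing problems.
\emph{SIAM Journal on Computing}, 37:630--652, 2007.

\bibitem[HR17]{hr17}
R.~Hoberg and T.~Rothvoss.
An improved deterministic rescaling for linear programming algorithms.
In \emph{IPCO}, 2017. arXiv:1612.04782.

\bibitem[JSWZ21]{jswz21}
S.~Jiang, Z.~Song, O.~Weinstein, and H.~Zhang.
A faster algorithm for solving general LPs.
In \emph{STOC}, 2021.

\bibitem[Kar84]{k84}
N.~Karmarkar.
A new polynomial-time algorithm for linear programming.
\emph{Combinatorica}, 4:373--395, 1984.

\bibitem[Kha79]{k79}
L.~G. Khachiyan.
A polynomial algorithm in linear programming.
\emph{Doklady Akademii Nauk SSSR}, 244:1093--1096, 1979.

\bibitem[KJ01]{kj01}
E.~Kofman and S.~Junco.
Quantized-state systems: a DEVS approach for continuous system simulation.
\emph{Transactions of the Society for Computer Simulation International}, 18, 2001.

\bibitem[LTF26]{ltf26}
Y.~Li, J.~Tang, and C.~Fang.
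Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations.
arXiv:2612.15390, 2026.

\bibitem[Ope26]{o26}
OpenAI.
An upper bound of $9/4$ for the matrix multiplication exponent.
Preprint, 2026.

\bibitem[PS17]{ps17}
J.~Pe\~na and N.~Soheili.
Solving conic systems via projection and rescaling.
\emph{Mathematical Programming}, 166, 2017. arXiv:1512.06154.

\bibitem[Ren88]{r88}
J.~Renegar.
A polynomial-time algorithm, based on Newton's method, for linear programming.
\emph{Mathematical Programming}, 40:59--93, 1988.

\bibitem[Sio58]{s58}
M.~Sion.
On general minimax theorems.
\emph{Pacific Journal of Mathematics}, 8:171--176, 1958.

\bibitem[Son19]{son19}
Z.~Song.
\emph{Matrix Theory: Optimization, Concentration, and Algorithms}.
Ph.D. thesis, The University of Texas at Austin, 2019.

\bibitem[Son26]{son26}
Z.~Song.
Solving linear programs in the matrix multiplication time.
arXiv:2611.07980, 2026.

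\bibitem[Str69]{s69}
V.~Strassen.
Gaussian elimination is not optimal.
\emph{Numerische Mathematik}, 13:354--356, 1969.

\bibitem[Vai89]{v89}
P.~M. Vaidya.
Speeding-up linear programming using fast matrix multiplication.
In \emph{FOCS}, 1989.

\bibitem[You14]{y14}
N.~E. Young.
Nearly linear-work algorithms for mixed packing/covering and facility-location
linear programs.
arXiv:1407.3015, 2014.

\bibitem[YTM94]{ytm94}
Y.~Ye, M.~J. Todd, and S.~Mizuno.
An $O(\sqrt nL)$-iteration homogeneous and self-dual linear programming
algorithm.
\emph{Mathematics of Operations Research}, 19:53--67, 1994.

\end{thebibliography}

\section*{Acknowledgements and AI Disclosure}

The running-time bound, and the plan of using one projection per
constant-factor gain, are due to Zhao Song~\cite{son26}. The proofs and text of
this paper were produced by an AI model. They have not been checked by a proof
assistant, and the algorithms have not been implemented.

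\end{document}
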